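\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Cond}{\mathsf{Cond}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\Shrink}{\mathsf{Shrink}}
\newcommand{\Reduce}{\mathsf{Reduce}}
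\newcommand{\Select}{\mathsf{Select}}
\newcommand{\Heavy}{\mathrm{Heavy}}
\newcommand{\poly}{\operatorname{poly}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{The Optimal Entropy Gap Against Online Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniform online non-oblivious symbol fixing (oNOSF) source has $\ell$ blocks of $n$ bits. An unknown $\beta$ fraction of the blocks are set by an adversary who sees the earlier blocks, and the others are uniform. Chattopadhyay, Gurumukhani, Ringach and Servedio asked whether these sources have condensers with constant entropy gap, or extractors with constant seed length.

We show that for small constant error they have neither, and we determine the order of both quantities. Let $N=\ell n$, suppose that $\rho N$ output bits are wanted, and let $K\ge1$ be an integer with $K<(1-\rho)/\beta<K+1$. For every constant error below $1/(K+1)$, the optimal entropy gap is $\Theta(\log^{(K-1)}N)$ and the optimal seed length is $\Theta(\log^{(K)}N)$, where $\log^{(j)}$ is the $j$-fold logarithm. Thus each further logarithm costs $\beta N$ bits of output.

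Both optima are attained by explicit constructions, for every block length. The case $n=1$ refutes the conjecture that online bit-fixing sources cannot be condensed.

The lower bound extends to protocols with several rounds. When a constant number of players sample $m$ bits in $r$ rounds with small constant error, the optimal entropy gap is $\Theta(\log^{(r-1)}m)$, whether one player is bad or all but one are.
\end{abstract}

\section{Introduction}

Algorithms and protocols are designed for uniform random bits, but the randomness that they receive is often defective, and part of it may come from an adversary. For many models of defective randomness, no deterministic procedure recovers uniform bits. One then asks for a \emph{condenser}, whose output is only required to miss a small amount of entropy.

Recall that $\X$ has \emph{min-entropy} at least $k$ if it takes no value with probability above $2^{-k}$.

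\begin{definition}
A random variable on $\zo^m$ has \emph{entropy gap $\Delta$ with error $\eps$} if it is within statistical distance $\eps$ of one with min-entropy at least $m-\Delta$. A \emph{condenser} for a family of sources, with gap $\Delta$ and error $\eps$, is a function whose output has this property on every source in the family. A \emph{seeded extractor} also receives $d$ independent uniform bits, and has gap $0$.
\end{definition}

The gap measures the loss in applications. An event of probability $p$ under the uniform distribution has probability at most $2^{\Delta}p+\eps$ under the condensed one. A constant gap therefore costs a constant factor, while a gap of $\log m$ costs a factor of $m$.

We study the following sources, introduced in \cite{AORSV20}. They model randomness that is contributed in sequence by parties who are not all honest, as in a blockchain.

\begin{definition}
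A \emph{uniform oNOSF source} with at most $b$ bad blocks is a random variable $(\X_1,\dots,\X_\ell)$ on $(\zo^n)^\ell$ for which there is a set $B\subseteq[\ell]$, $|B|\le b$, with the following property. The \emph{good} blocks, those outside $B$, are independent and uniform. Each \emph{bad} block is an arbitrary function of the blocks before it. When $n=1$ the source is called an \emph{oNOBF source}.
\end{definition}

Throughout, $N=\ell n$ is the total length and $\beta=b/\ell$. We write $\log^{(j)}$ and $\exp^{(j)}$ for the $j$-fold iterates of $\log_2 x$ and $2^x$, the $0$-fold iterate being the identity.

\paragraph{The results in brief} Chattopadhyay, Gurumukhani, Ringach and Servedio \cite{CGRS24} gave the first explicit condensers for these sources. They asked whether the gap can be made constant, and whether a seed of constant length suffices for extraction. We answer both questions negatively and find the true order of both quantities. It is an iterated logarithm, whose depth is fixed by the fraction of bad blocks and the output length. We attain it explicitly for all block lengths, and we prove a tight bound of the same kind for multi-round collective sampling.

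\paragraph{Organization} Section~\ref{sec:previous} reviews earlier work, and Sections~\ref{sec:results} and~\ref{sec:limits} state the results. Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:sampling} gives the application to collective sampling. After the preliminaries in Section~\ref{sec:prelim}, the constructions are in Section~\ref{sec:upper} and the lower bounds are in Section~\ref{sec:lower}.

\subsection{Previous Work}\label{sec:previous}

\paragraph{Extractors} Seedless extraction with small error is impossible already when $\beta=0.01$ \cite{AORSV20}. Extractors with constant error are given in \cite{CGRS24} for $\beta=O(1/\log\ell)$, and for $\beta=O(1/\log^*\ell)$ when $n\ge\log\ell$.

\paragraph{Condensers} No condenser beats output entropy rate $1/2$ when $\beta\ge1/2$ \cite{CGR24}. For $\beta=0.49$, the following was known.
\begin{itemize}
\item Condensers with gap $O(\log(n/\eps))$ exist when $n\ge2^{\omega(\ell)}$ \cite{CGR24}.
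\item There are explicit condensers with gap $\poly(\log(\ell)/\eps)\cdot\log n$ and about $0.001N$ output bits when $n\ge\poly(\log(\ell)/\eps)$ \cite{CGRS24}.
\item Condensers with gap $O(\ell+\log(n/\eps))$ exist when $n$ is at least a large constant \cite{CGRS24}.
\end{itemize}
It was conjectured in \cite{CGRS24} that for $n=1$ the entropy rate cannot be improved at all. We know of no earlier result that excludes constant gap when most blocks are good and the output is much shorter than the input. For Chor--Goldreich sources, in which every block has entropy, constant gap is achievable at constant block length \cite{DMOZ23}; longer blocks are treated in \cite{GLZ24}.

\paragraph{Random selection} Collective sampling goes back to \cite{GGL98}. Sanghvi and Vadhan \cite{SV08} showed that two players, one of them bad, need about $\log^*m$ rounds to select an $m$-bit string. Theirs is the closest work to our lower bounds. Multi-player protocols with log-star many rounds appear in \cite{RZ01,GVZ06}. The lower bounds on coin flipping in \cite{RSZ02,CGRS25,CG26,Fri26} are of a different kind: they need the number of players to grow, whereas ours are driven by the output length.

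\subsection{This Work: Optimal Condensers}\label{sec:results}

Our main result is the following.

\begin{thm}\label{thm:main}
Fix $\beta,\rho\in(0,1)$ and an integer $K\ge1$ with
\[
K<\frac{1-\rho}{\beta}<K+1,
\]
and fix $0<\eps<1/(K+1)$. Consider uniform oNOSF sources of total length $N=\ell n$ with at most $b=\beta\ell$ bad blocks, and functions with $\lfloor\rho N\rfloor$ output bits and error $\eps$. As $N\to\infty$, uniformly in the block length $n$:
\begin{enumerate}
\item the least entropy gap of a seedless condenser is $\Theta(\log^{(K-1)}N)$;
\item the least seed length of a seeded extractor is $\Theta(\log^{(K)}N)$.
\end{enumerate}
Both are attained by functions computable in time $\poly(N)$.
\end{thm}

Table~\ref{tab:example} gives an example.

\begin{table}[ht]
\centering
\begin{tabular}{ccc}
\toprule
Output length $\rho N$ & Optimal entropy gap & Optimal seed length\\
\midrule
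$0.4<\rho<0.7$ & $\Theta(N)$ & $\Theta(\log N)$\\
$0.1<\rho<0.4$ & $\Theta(\log N)$ & $\Theta(\log\log N)$\\
$0<\rho<0.1$ & $\Theta(\log\log N)$ & $\Theta(\log\log\log N)$\\
\bottomrule
\end{tabular}
\caption{Theorem~\ref{thm:main} when $30\%$ of the blocks are bad, for constant error below $1/4$.}
\label{tab:example}
\end{table}

The upper bounds come from the next theorem, with $\gamma=1-K\beta-\rho$.

\begin{thm}[Consequence of Theorem~\ref{thm:online}]\label{thm:upper}
Fix an integer $K\ge1$ and $\beta,\gamma>0$ with $K\beta+\gamma<1$. For uniform oNOSF sources of total length $N$ with at most a $\beta$ fraction of bad blocks, of any block length, there are an explicit condenser with gap $O(\log^{(K-1)}N)$ and an explicit extractor with seed length $O(\log^{(K)}N)$. Both output $\lfloor(1-K\beta-\gamma)N\rfloor$ bits and have error $o(1)$.
\end{thm}

Taking $K=2$ and $n=1$ gives output entropy rate $1-o(1)$ for oNOBF sources with any constant $\beta<1/2$. This refutes the conjecture of \cite{CGRS24}, and supplies the explicit condensers for constant block length that are asked for there.

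\subsection{Limits on Condensing from oNOSF Sources}\label{sec:limits}

One inequality covers both condensers ($d=0$) and seeded extractors ($\Delta=0$). Its parameters need not be constant.

\begin{thm}\label{thm:lower}
Let $K\ge1$ be an integer, let $\eps<1/(K+1)$, and put $\eta=\frac{1-(K+1)\eps}{3K+1}$. Let $f:(\zo^n)^\ell\times\zo^d\to\zo^m$. Suppose that $f(\X,\U_d)$ has gap $\Delta\ge0$ with error $\eps$ for every uniform oNOSF source $\X$ with at most $b$ bad blocks. Then
\[
m\le\max\{0,\ell-(K+1)b\}\cdot n+\exp^{(K-1)}\Big(2^{d+3}\big(\Delta+\log(1/\eta)\big)\Big).
\]
\end{thm}

In the setting of Theorem~\ref{thm:main}, $m$ exceeds the first term by $\Omega(N)$, which gives both lower bounds stated there. Choosing $K$ so that the first term vanishes gives a bound for every output length.

\begin{corollary}\label{cor:noconstant}
Fix an integer $k\ge2$ and $\eps<1/k$, and suppose $b\ge\ell/k$. Every condenser with $m$ output bits and error $\eps$ has gap at least $\frac18\log^{(k-2)}m-O(1)$. Every seeded extractor with $m$ output bits and error $\eps$ has seed length at least $\log^{(k-1)}m-O(1)$.
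\end{corollary}

For instance, when $49\%$ of the blocks are bad, every condenser with error $1/4$ has gap $\Omega(\log m)$. The condition on $\eps$ is almost necessary. With $\ell=k$ and $b=1$, the address extractor of \cite{CGRS24} has gap $0$ and error $1/(k-1)$.

\section{Proof Overview}\label{sec:overview}

\subsection{Where the Iterated Logarithm Comes From}

Mark off $K-1$ intervals $I_2,\dots,I_K$ at the end of the source, each slightly longer than $\beta N$, and let $I_1$ be the rest. Every interval contains good bits, and $I_1$ contains about $(1-K\beta)N$ of them.

Suppose that we can take $O(\log^{(j-1)}N)$ bits from $I_j$, a constant fraction of them good. The bits from $I_K$ serve as a weak seed that condenses the bits from $I_{K-1}$. The result is a seed for the bits from $I_{K-2}$, and so on back to $I_1$, as in block-source extraction \cite{NZ96}. The only loss is the length of the last seed. Two obstacles remain: we must find the good bits, and no explicit condenser is known that accepts an arbitrary weak seed.

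\subsection{Finding Good Bits}

We sample positions using the source itself. As in \cite{CGRS24}, this needs a very short string with some entropy. There it is obtained from the elimination procedure of \cite{RZ01}, which needs blocks of logarithmic length.

With one-bit blocks, we instead let a window of $w$ bits veto every $w$-bit string at distance noticeably less than $w/2$ from it. A window vetoes an exponentially small fraction of the strings. Yet if most of its bits are good, it vetoes any given string with probability at least $2^{-w}$, whatever the adversary does. Reporting the first string that survives a group of windows shortens the input polynomially and leaves some entropy. We alternate this step with sampling until the string is short enough.

The procedure works only where good bits are in the majority. The adversary can postpone that until time about $2\beta N$, but only by spending its budget. A counting argument shows that good bits then remain where we need them.

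\subsection{Condensing with Weak Seeds}

A condenser that accepts weak seeds can be found by exhaustive search on inputs of length $O(\log\log\log N)$. We lift it three times, gaining an exponential each time. A lift XORs extractors with geometrically decreasing seeds, as in \cite{CGRS24}, and the seeds are produced recursively from separate parts of the source. A similar lengthening of seeds is used in \cite{GLZ24}. To keep almost all the entropy, we use an extractor that still works when an arbitrary function of its input is added to its output.

\subsection{The Lower Bound}

We follow the backward induction of \cite{SV08}, with a random target set. The quantity that we track is the probability carried by \emph{heavy} outputs under honest play.

Suppose that once some interval has been revealed, the output is concentrated on $D$ values. If it was not already concentrated on $2^{O(\Delta D)}$ values before that interval, then an adversary who owns the interval can choose among many disjoint sets of $D$ values. One of these lies inside the target set, although the target set is too sparse to be hit often. Each interval thus costs one exponential and an additive $\eps$. The argument only ever corrupts one interval at a time, so an honest majority does not help.

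\section{Application to Collective Sampling}\label{sec:sampling}

In an $r$-round protocol in the full information model, each of $\ell$ players broadcasts a uniform string in every round. The strings may have any finite length, and the output is a function of all of them. A fixed set of bad players chooses its strings in each round after seeing those of the good players. In \emph{$\eps$-collective sampling} \cite{CGRS24}, the output must have a small entropy gap with error $\eps$.

A condenser for oNOSF sources is such a protocol in which the players speak once each, in order. Theorem~\ref{thm:main} settles that case. Lower bounds for general protocols were posed as an open problem in \cite{CGRS24}, and we prove the following.

\begin{thm}\label{thm:rounds}
Let $1\le b<\ell$, $k=\lceil\ell/b\rceil$, $\eps<1/(rk+1)$ and $\eta=\frac{1-(rk+1)\eps}{5rk}$. Suppose that an $r$-round protocol outputs $m$ bits with gap $\Delta\ge0$ and error $\eps$ against every set of at most $b$ bad players. Then
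\[
m\le\exp^{(r-1)}\Big(10k\big(\Delta+\log(1/\eta)\big)\Big).
\]
Conversely, for fixed $\ell$ and $r$ there is an $r$-round protocol with gap $O(\log^{(r-1)}m)$ and error $o(1)$ against every set of $\ell-1$ bad players.
\end{thm}

The case $r=1$ says that the gap is $\Omega(m)$, which was shown in \cite{CGR24} for a constant number of players. The converse is a routine companion to the lower bound; compare \cite{GVZ06,GLZ24}.

\section{Preliminaries}\label{sec:prelim}

Logarithms have base $2$, $\U_d$ is uniform on $\zo^d$, and $\mu(S)=|S|/2^m$ for $S\subseteq\zo^m$. \emph{Explicit} means computable in polynomial time. A statement that holds ``given $\F$'' holds conditioned on every value of $\F$.

\subsection{Basic Probability Notions}

\begin{fact}\label{fact:test}
Let $\Delta\ge0$. A random variable $\Z$ on $\zo^m$ has gap $\Delta$ with error $\eps$ if and only if $\Pr[\Z\in S]\le2^\Delta\mu(S)+\eps$ for all $S\subseteq\zo^m$.
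\end{fact}
\begin{proof}
The forward direction is immediate. Conversely, let $S$ consist of the points of probability above $2^{\Delta-m}$. Their total excess over $2^{\Delta-m}$ is at most $\eps$. Move this excess to other points without exceeding $2^{\Delta-m}$, which is possible because $2^\Delta\ge1$.
\end{proof}

In particular, truncating a string increases neither its gap nor its error. We also use the standard chain rule. If $\X$ has min-entropy $k$ and $\V$ has $v$ bits, then except with probability $\eps$ over $\V$, the conditional min-entropy of $\X$ is at least $k-v-\log(1/\eps)$.

\begin{definition}
A random variable on $\zo^N$ is an \emph{online source} with bad set $B\subseteq[N]$ if every bit outside $B$ is uniform given the earlier bits. The \emph{bad fraction} of a set $C$ of positions is $|B\cap C|/|C|$.
\end{definition}

A uniform oNOSF source, read bit by bit, is an online source with the same bad fraction. If we condition on a prefix of an online source, then any fixed subsequence of the later bits is again an online source.

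\subsection{Extractors}

A function $E:\zo^n\times\zo^d\to\zo^m$ is a \emph{$(k,\eps)$-extractor} if $E(\X,\U_d)$ is $\eps$-close to $\U_m$ whenever $\X$ has min-entropy at least $k$. It is \emph{strong} if the pair of seed and output is $\eps$-close to uniform. We use two constructions.

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
For every constant $\alpha>0$, all $n\ge k$ and all $\eps>0$, there is an explicit $(k,\eps)$-extractor with $d=O(\log(n/\eps))$ and $m\ge(1-\alpha)k$.
\end{theorem}

\begin{theorem}[\cite{TZS06}]\label{thm:tzs}
Whenever $\eps\le1/2$ and $3m\sqrt n\log(n/\eps)\le k\le n$, there is an explicit strong $(k,\eps)$-extractor with $m$ output bits and $d=\log n+O(\log m)+O(\log(1/\eps))$.
\end{theorem}

\section{Explicit Condensers for oNOSF Sources with Any Block Length}\label{sec:upper}

We prove Theorem~\ref{thm:upper} for all online sources. In this section every parameter described as fixed is a constant, lengths are sufficiently large, and asymptotic notation depends only on the fixed parameters.

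\begin{theorem}\label{thm:online}
Fix an integer $K\ge1$ and $\beta,\gamma>0$ with $K\beta+\gamma<1$. Let $m=\lfloor(1-K\beta-\gamma)N\rfloor$. There are explicit functions $\Cond:\zo^N\to\zo^m$ and $\Ext:\zo^N\times\zo^d\to\zo^m$, with $d=O(\log^{(K)}N)$, such that the following holds. For every online source $\X$ with bad fraction at most $\beta$, $\Cond(\X)$ has gap $O(\log^{(K-1)}N)$ with error $o(1)$, and $\Ext(\X,\U_d)$ is $o(1)$-close to uniform.
\end{theorem}

We need three tools. The first reads short strings with constant entropy rate from the source. We call these strings \emph{probes}.

\begin{lemma}\label{lem:probes}
Fix $\eta\in(0,1/2)$ and integers $T,M\ge2$. There is $\delta>0$ such that the following holds for all large powers of two $L$. Cut a suffix of an online source into at most $M$ \emph{pieces} of length $L$. Call a piece \emph{honest} if its bad fraction is at most $1/2-\eta$, and \emph{live} if its bad fraction is at most $1-\eta$.

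For each piece $i$ and each integer $t$ with $\log^{(T-1)}L\le t\le L$, there is a $t$-bit string $\Y_i(t)$, computed explicitly from the first $i$ pieces, with the following property. Suppose that piece $i$ is live and is preceded by at least $T$ honest pieces. Then with probability $1-o(1)$ over the bits before piece $i$, the conditional min-entropy of $\Y_i(t)$ is at least $\delta t$.
\end{lemma}

We prove this in Section~\ref{sec:probes}. The second tool uses probes as a seed, and it is convenient to state it abstractly.

\begin{definition}
A \emph{history} is a sequence of random variables $\F_0,\F_1,\dots$, each of which determines the earlier ones. A \emph{$\delta$-probe system} consists of a history and, for each piece $i\ge1$ and each length $t$ in use, a $t$-bit string $\Y_i(t)$ determined by $\F_i$. Piece $i$ is \emph{ready} if every $\Y_i(t)$ has min-entropy at least $\delta t$ given $\F_{i-1}$.
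\end{definition}

\begin{lemma}\label{lem:weak}
Fix $\alpha,\delta\in(0,1)$ and integers $h,M\ge1$. Let $\Omega(n)\le k\le n$ and $m\le(1-\alpha)k$. There is a function $\Cond_h$ that takes an $n$-bit string $\X$ and the probes of at most $M$ pieces, outputs $m$ bits, and has the following properties.
\begin{enumerate}
\item It reads $O(1)$ probes, each of length $\Omega(\log^{(h)}n)$ and $O(\log n)$.
\item Suppose that the probes form a $\delta$-probe system with at least $h$ ready pieces, and that $\X$ is determined by $\F_0$ and has min-entropy at least $k$. Then the output has gap $O(\log n)$ with error $o(1)$.
\item It runs in time $\poly(n)+\exp^{(2)}(O(\log^{(h-1)}n))$, which is polynomial for $h=4$.
\end{enumerate}
\end{lemma}

The third tool passes a small gap back along a chain of blocks.

\begin{lemma}\label{lem:chain}
For every $\alpha\in(0,1/4]$ there is $A\ge6$ such that the following holds for each fixed $J\ge1$. Let $\F_0,\dots,\F_J$ be a history. For $j\in[J]$, let $\X_j$ be a string of length $O(\log^{(j-1)}N)$ that is determined by $\F_j$ and has min-entropy at least $k_j$ given $\F_{j-1}$. Here $k_1=\Omega(N)$, and $k_j=A\log^{(j-1)}N$ for $j\ge2$. Let $\W$ have length at least $\frac A2\log^{(J)}N$, and suppose that given $\F_J$ it has gap $\Delta=o(\log^{(J)}N)$ with error $o(1)$.

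Then an explicit function of $\X_1,\dots,\X_J,\W$ outputs $\lfloor(1-\alpha)k_1\rfloor$ bits with gap $\Delta$ and error $o(1)$.
\end{lemma}

We prove the last two lemmas in Section~\ref{sec:weak}. We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:online}]
For $K=1$, every $m$-bit string has gap at most $N$, and the extractor is given by Theorem~\ref{thm:guv}. So let $K\ge2$, which implies $\beta<1/2$.

\paragraph{The intervals} Put $\gamma_0=\gamma/(4K)$, $\eta=\gamma_0/16$ and $T=K+4$. Let $L$ be the largest power of two that is at most $\gamma_0N/(2T)$, and let $q=\lceil(\beta+\gamma_0)N/L\rceil$. Then $qL\le(\beta+2\gamma_0)N$, so $KqL\le N$. Cut the last $KqL$ bits into $Kq=O(1)$ pieces of length $L$.

Let $I_2,\dots,I_K$ be the last $K-1$ runs of $q$ pieces. Let $I_1$ consist of all earlier positions, including the first $q$ pieces. The number of good positions in $I_1$ is at least
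\[
N-(K-1)(\beta+2\gamma_0)N-\beta N\ \ge\ (1-K\beta-\gamma/2)N=:k_1.
\]

\begin{claim}\label{claim:ready}
For $2\le j\le K$, the interval $I_j$ contains at least $T$ live pieces that are each preceded by at least $T$ honest pieces.
\end{claim}
\begin{proof}
Measure numbers of positions in units of $L$, and call the result \emph{mass}. The total bad mass is at most $b_0=\beta N/L$. Put $g=\gamma_0N/L$, so that $q\ge b_0+g$, $g\ge2T$ and $\eta N/L=g/16$.

Number the $q$ pieces before $I_j$ and the $q$ pieces of $I_j$ from $1$ to $2q$. The number of these that are not honest is at most
\[
\frac{b_0}{1/2-\eta}\le2b_0+8\eta b_0\le2b_0+g/4.
\]
So the $T$-th honest piece exists, and its index satisfies $u\le2b_0+3g/4<2q$.

We show that the pieces of $I_j$ after piece $u$ have good mass at least $g$. If $u\le q$, their good mass is at least $q-b_0\ge g$. If $u>q$, note that the first $u$ pieces have bad mass at least $(u-T)(1/2-\eta)$. The good mass after them is therefore at least
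\[
2q-u-b_0+(u-T)(1/2-\eta)\ \ge\ 2q-b_0-\frac u2-\frac T2-\eta u\ \ge\ 2g-\frac{3g}8-\frac g4-\frac g{16}\ \ge\ g.
\]
The pieces of $I_j$ that are not live contribute good mass at most $\eta q\le g/16$. Hence at least $15g/16\ge T$ pieces of $I_j$ after piece $u$ are live.
\end{proof}

\paragraph{The probe system} Take the probes and the constant $\delta$ from Lemma~\ref{lem:probes}. We will use $O(1)$ probes, of lengths between $\Omega(\log^{(K+2)}N)$ and $O(\log N)$. These lengths are allowed because $T-1=K+3$.

For the analysis only, modify the probes of the pieces in Claim~\ref{claim:ready}. Whenever the bits before such a piece leave one of its probes with less than the promised min-entropy, replace that probe by a fresh uniform string. This changes the output with probability $o(1)$. Let the history after a piece consist of all source bits and fresh strings up to the end of that piece. We obtain a $\delta$-probe system in which each of $I_2,\dots,I_K$ contains at least $4$ ready pieces.

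\paragraph{The construction} Let $\alpha=\min\{\gamma/2,1/4\}$, so that $(1-\alpha)k_1\ge m$, and take $A$ from Lemma~\ref{lem:chain}. Let $\X_1$ be the bits in $I_1$. It has min-entropy at least $k_1$. For $j\ge2$, let $\X_j$ be the concatenation, over the pieces of $I_j$, of the probes of length $\lceil(A/\delta)\log^{(j-1)}N\rceil$. One of these pieces is ready, so $\X_j$ has min-entropy at least $A\log^{(j-1)}N$ given the history before $I_j$.

For $\Ext$, apply Lemma~\ref{lem:chain} with $J=K$ and $\Delta=0$, taking $\W$ to be the uniform seed.

For $\Cond$, apply $\Cond_4$ to $\X_{K-1}$ and the probes of $I_K$, and call the result $\W$. The string $\X_{K-1}$ has length $\Theta(\log^{(K-2)}N)$. So given the history before $I_{K-1}$, the string $\W$ has gap $\Delta=O(\log^{(K-1)}N)$ with error $o(1)$. If $K=2$, let $\W$ have $m$ bits and output it. If $K\ge3$, let $\W$ have $\lceil\frac A2\log^{(K-2)}N\rceil$ bits and apply Lemma~\ref{lem:chain} with $J=K-2$. Finally, truncate all outputs to $m$ bits.
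\end{proof}

\subsection{Constructing the Probes}\label{sec:probes}

The probes are built from the following function.

\begin{lemma}\label{lem:reduce}
For every $\eta\in(0,1/2)$ there is $C_1$ such that the following holds for all large powers of two $L$. There is an explicit $\Reduce:\zo^L\to\zo^s$, with $(\log L)^{100}\le s\le(\log L)^{C_1}$, whose output has min-entropy at least $s^{0.7}$ on every online source with bad fraction at most $1/2-\eta$.
\end{lemma}

We also need a sampler that returns distinct positions. It comes from an extractor in the standard way \cite{Zuc97,Vad04}.

\begin{lemma}\label{lem:samp}
For every $\eta\in(0,1/2)$ there is $C_0$ such that the following holds for all large $U$. Let $D\le U$ be powers of two, and let $s$ satisfy $s\ge(\log U)^{100}$ and $D\ge s(\log U)^{C_0}$. There is a map $\Samp$ from $\zo^s$ to the $D$-element subsets of $[U]$, computable in time $\poly(U)$, such that for every $B\subseteq[U]$, all but at most $2^{s^{0.6}}$ strings $z$ satisfy
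\[
|\Samp(z)\cap B|/D\le|B|/U+\eta.
\]
\end{lemma}
\begin{proof}
The case $D=U$ is trivial. Otherwise, Theorem~\ref{thm:tzs} gives a strong $(s^{0.6},\eta)$-extractor $E$ on $s$ bits with $\log(U/D)\le s^{0.01}$ output bits. It has at most $s(\log U)^{C_0}\le D$ seeds, so we may pad its seed to $\log D$ bits. Identify $[U]$ with the pairs of a seed and an output, and let $\Samp(z)=\{(y,E(z,y)):y\in\zo^{\log D}\}$. If more than $2^{s^{0.6}}$ strings violated the inequality, the uniform distribution on them would contradict strong extraction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:probes}]
Put $\theta=\eta/(2T)$. Apply Lemmas~\ref{lem:reduce} and~\ref{lem:samp} with parameter $\theta$, and let $C_2=C_0+C_1$. For powers of two with $(\log U)^{C_2}\le D\le U$, let $\Select_{U,D}=\Samp\circ\Reduce$. This maps $U$ bits to a $D$-element subset of any ordered set of $U$ positions.

Suppose that the input is an online source with bad fraction at most $1/2-\theta$, and that the set of $U$ positions is fixed. Then the bad fraction of the subset exceeds that of the set by more than $\theta$ with probability at most
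\begin{equation}\label{eq:select}
2^{s^{0.6}-s^{0.7}}\le1/U.
\end{equation}

Let $L_0=L$, and let $L_h$ be the least power of two that is at least $(\log L_{h-1})^{C_2}$. By induction, $\log L_h=O(\log^{(h+1)}L)$ for $h\ge1$. Hence $2^ML_T\le\log^{(T-1)}L$ for large $L$.

A \emph{guess} is a sequence of pieces $P_1<\dots<P_T$. A guess defines nested committees as follows. For every piece $Q$, let $\mathcal C_0(Q)=Q$. For $h\in[T]$ and $Q$ after $P_h$, let $\mathcal C_h(Q)\subseteq\mathcal C_{h-1}(Q)$ be chosen by $\Select_{L_{h-1},L_h}$, applied to the bits in $\mathcal C_{h-1}(P_h)$.

Given $t$, let $D$ be the largest power of two that is at most $t/2^M$. Choose $h\in[T]$ with $L_h\le D\le L_{h-1}$. For each guess that ends before piece $i$, choose $D$ positions of $\mathcal C_{h-1}(i)$ by applying $\Select_{L_{h-1},D}$ to the bits in $\mathcal C_{h-1}(P_h)$. Let $\Y_i(t)$ be the concatenation, over these guesses, of the bits in the chosen positions, padded to length $t$. There are at most $2^M$ guesses, so the bits fit.

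Now consider a guess that consists of honest pieces before the live piece $i$. For each level $h'$, all the sets $\mathcal C_{h'-1}(\cdot)$ are determined by the bits before $P_{h'}$. Condition on those bits. If no earlier selection has raised a bad fraction by more than $\theta$, then $\mathcal C_{h'-1}(P_{h'})$ has bad fraction at most $1/2-\eta+(T-1)\theta\le1/2-\theta$. So \eqref{eq:select} applies at level $h'$.

There are $O(1)$ selections, and $L_T\to\infty$, so they all succeed with probability $1-o(1)$. This event is determined before piece $i$. When it occurs, the $D$ chosen positions have bad fraction at most $1-\eta+T\theta=1-\eta/2$. Then $\Y_i(t)$ has conditional min-entropy at least $\eta D/2\ge\delta t$, where $\delta=\eta/2^{M+2}$.
\end{proof}

\subsubsection{Constructing $\Reduce$}

The basic step shortens the source polynomially. It adapts the elimination idea of \cite{RZ01}, with Hamming balls in place of single symbols.

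\begin{lemma}\label{lem:shrink}
For every $\theta\in(0,1/2)$ there is $c\in(0,1/2)$ such that the following holds for all large $D$. There is an explicit $\Shrink:\zo^D\to\zo^{\lfloor D^{1-c}\rfloor}$ whose output has min-entropy at least $D^{0.8}$ on every online source with bad fraction at most $1/2-\theta$.
\end{lemma}
\begin{proof}
Let $w=\lfloor(\log D)/10\rfloor$, and cut the input into $\lfloor D/w\rfloor$ windows of $w$ bits. A window \emph{vetoes} every string of $\zo^w$ within Hamming distance $(1-\theta)w/2$ of it. By Hoeffding's inequality, it vetoes at most an $e^{-\theta^2w/2}$ fraction of the strings.

Arrange the windows in groups of $g=\lceil e^{\theta^2w/2}\rceil-1$, the last group possibly being smaller. No group can veto every string. For each group, output the first string that none of its windows vetoes. The output has length at most $D/g+w\le D^{1-c}$ for some $c=c(\theta)>0$, and we pad it to the stated length.

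Call a window \emph{fine} if it has at most $(1-\theta)w/2$ bad bits. At most $\frac Dw\cdot\frac{1-2\theta}{1-\theta}\le(1-\theta)\frac Dw$ windows are not fine, so at least $\theta D/w-1$ are fine.

Fix a possible output, and let $y$ be the string that it assigns to the group of some fine window. Given all the bits before the window, its good bits all agree with $y$ with probability at least $2^{-w}$. In that case the window vetoes $y$, whatever its bad bits are, and the fixed output does not occur. So the fixed output has probability at most
\[
(1-2^{-w})^{\theta D/w-1}\le2^{-D^{0.8}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Let $\theta=\eta/3$, and take $c$ and $C_0$ from Lemmas~\ref{lem:shrink} and~\ref{lem:samp} with parameter $\theta$. Let $Q_0=\lceil(4/c)\log\log L\rceil$, and let $R$ be the least power of two that is at least $Q_0/\theta$. Then $2^R\le(\log L)^a$ for a constant $a=a(\eta)$.

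Cut the input into $R$ segments of length $U=L/R$. Call a segment \emph{fine} if its bad fraction is at most $1/2-2\theta$. The fraction of segments that are not fine is at most $\frac{1/2-3\theta}{1/2-2\theta}\le1-2\theta$. So at least $Q_0$ segments are fine.

Let $A=\max\{300,2C_0/c,8a\}$. Put $D_1=U$, and let $D_{i+1}$ be the least power of two that is at least $D_i^{1-c/2}$. Let $Q$ be the first index with $D_{Q+1}<(\log L)^A$. For $i\le Q$ we have $D_i^{1/2}\le D_{i+1}\le D_i^{1-c/4}$. Hence $Q\le Q_0$ and
\[
(\log L)^A\le D_Q\le(\log L)^{2A}.
\]

For every increasing sequence of $Q$ segments, do the following. Let $\Z_1$ be $\Shrink$ applied to the first segment. For $i<Q$, use $\Samp(\Z_i)$ to choose $D_{i+1}$ positions in the next segment of the sequence, and let $\Z_{i+1}$ be $\Shrink$ applied to the bits in those positions. Lemma~\ref{lem:samp} applies, since $\Z_i$ has length $s_i=\lfloor D_i^{1-c}\rfloor\ge(\log U)^{100}$ and $D_{i+1}\ge s_iD_i^{c/2}\ge s_i(\log U)^{C_0}$.

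The output of $\Reduce$ is the concatenation of $\Z_Q$ over all sequences, padded to length $s=2^RD_Q$. This takes time $\poly(L)$, and $(\log L)^{100}\le s\le(\log L)^{a+2A}$.

Consider a sequence of fine segments. We show by induction that $\Z_i$ has min-entropy at least $D_i^{0.8}-1$. For $i=1$ this is Lemma~\ref{lem:shrink}. If it holds for $i$, then the next set of positions has bad fraction above $1/2-\theta$ with probability at most
\[
2^{D_i^{0.6}-D_i^{0.8}+1}\le2^{-D_{i+1}^{0.8}}.
\]
Otherwise, given the bits before the next segment, $\Z_{i+1}$ has min-entropy at least $D_{i+1}^{0.8}$. So each value of $\Z_{i+1}$ has probability at most $2\cdot2^{-D_{i+1}^{0.8}}$, which completes the induction.

The output therefore has min-entropy at least $D_Q^{0.8}-1$. This is at least $s^{0.7}$, because $2^R\le D_Q^{1/8}$.
\end{proof}

\subsection{Constructing Condensers with Weak Seeds}\label{sec:weak}

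We start with two ingredients. The first is an extractor that tolerates an arbitrary shift of its output. It is obtained by repeated extraction, as in \cite{WZ99}.

\begin{lemma}\label{lem:shift}
For every $\alpha\in(0,1)$ there is an integer $C$ such that the following holds. Let $n\ge k\ge C$, $m\le(1-\alpha)k$, $2^{-\alpha k/4}\le\eps\le1/2$ and $d\ge C\log(n/\eps)$. There is an explicit $E:\zo^n\times\zo^d\to\zo^m$ such that for every $S\subseteq\zo^m$, all but at most $\eps2^k$ strings $x$ satisfy
\begin{equation}\label{eq:shift}
\Pr[E(x,\U_d)\oplus z\in S]\le\mu(S)+\eps\qquad\text{for all }z\in\zo^m.
\end{equation}
\end{lemma}
\begin{proof}
Let $a=\lfloor\alpha k/8\rfloor$, $P=\lceil m/a\rceil=O(1)$ and $\eps_0=\eps/(2P)$. Take a $(2a,\eps_0)$-extractor with $a$ output bits from Theorem~\ref{thm:guv}. Let $E$ apply it to $x$ with $P$ independent seeds, concatenate the $P$ resulting chunks, and truncate to $m$ bits.

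Suppose that more than $\eps2^k$ strings $x$ violate \eqref{eq:shift}, each with some $z=\varphi(x)$. Let $\X$ be uniform on these strings. It has min-entropy at least $k-\log(1/\eps)$. We show that $\Z=E(\X,\U_d)\oplus\varphi(\X)$ is $\eps$-close to uniform, which is a contradiction.

Consider the $p$-th chunk, and fix the first $p-1$ seeds. The first $p-1$ chunks of $\Z$ and the $p$-th chunk of $\varphi(\X)$ are now functions of $\X$, with at most $m$ bits in total. Condition on them. Except with probability $\eps_0$, the min-entropy of $\X$ remains at least
\[
k-\log(1/\eps)-m-\log(1/\eps_0)\ge\alpha k/2-\log(2P)\ge2a.
\]
The $p$-th seed is independent of everything that has been fixed. So the $p$-th chunk of $\Z$ is, on average over the earlier chunks, $2\eps_0$-close to uniform. Summing over $p$ gives the claim.
\end{proof}

The second ingredient is the usual probabilistic construction of a seeded condenser; compare \cite{GLZ24,CGRS24}.

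\begin{lemma}\label{lem:brute}
For $n\ge2$, $m\le n$ and $d\ge1$, one can find in time $\exp^{(2)}(O(n+d))$ a function $G:\zo^n\times\zo^d\to\zo^m$ with the following property. If $\X$ has min-entropy at least $k$, and $\Y$ has min-entropy at least $k'$ given $\X$, then $G(\X,\Y)$ has gap $d+1$ with error $2^{m-k}+2n2^{-k'}$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:test}, only sets $S$ with $\mu(S)\le2^{-d-1}$ matter. Call $x$ \emph{exceptional} for $S$ if $G(x,y)\in S$ for at least $2n$ seeds $y$.

For a random $G$, the strings $x$ are exceptional independently, each with probability at most $(2^d\mu(S))^{2n}\le2^{-2n}$. So there are $2^m$ or more exceptional strings with probability at most $(2^n\cdot2^{-2n})^{2^m}$. There are at most $2^{2^m}$ sets $S$. Hence some $G$ has fewer than $2^m$ exceptional strings for every $S$, and exhaustive search finds one. For this $G$ we have $\Pr[G(\X,\Y)\in S]\le2^{m-k}+2n2^{-k'}$.
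\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weak}]
Let $r\le M$ be the number of pieces. If $r=0$, output zeros. We use induction on $h$, for all values of the other fixed parameters.

For $h=1$, let $\Y$ be the concatenation of the probes $\Y_i(\lceil(2/\delta)\log n\rceil)$ over $i\in[r]$, and output $G(\X,\Y)$. If some piece is ready, then $\Y$ has min-entropy at least $2\log n$ given $\X$. Lemma~\ref{lem:brute} gives all three properties.

\paragraph{Constructing $\Cond_{h+1}$} Take $C$ from Lemma~\ref{lem:shift}, and let $A=12C$. For $i\in[r]$ put
\[
d_i=A^{r-i+1}\lceil\log n\rceil,\qquad n_i=\lceil2d_i/\delta\rceil,\qquad\eps_i=2^{-d_i/(2C)}.
\]
Let $\W_i\in\zo^{d_i}$ be $\Cond_h$ applied to the string $\Y_i(n_i)$ and the probes of pieces $i+1,\dots,r$. In this call the entropy parameter is $\delta n_i$, and $\alpha$ is $1/2$. Since $C\log(n/\eps_i)\le d_i$, Lemma~\ref{lem:shift} gives a function $E_i$ with seed length $d_i$ and error $\eps_i$. The output is
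\[
\Z=\bigoplus_{i=1}^rE_i(\X,\W_i).
\]
Properties 1 and 3 follow by induction, because $n_i=\Theta(\log n)$.

\paragraph{Analysis} Let $p$ be the first ready piece. At least $h$ ready pieces follow it. By induction, given $\F_{p-1}$, the seed $\W_p$ has gap $\Delta'=O(\log\log n)$ with error $o(1)$.

Let $\V$ consist of the seeds $\W_i$ for $i>p$, together with all the probes that the recursive calls for $i<p$ read from pieces after $i$. These probes have total length $O(\log\log n)$. If $v$ is the length of $\V$, then
\[
v+\Delta'\le\sum_{i>p}d_i+O(\log\log n)\le3d_p/A.
\]
The history $\F_{p-1}$ determines $\X$ and every $\Y_i(n_i)$ with $i<p$. So there is a function $\varphi$ such that
\[
\Z=E_p(\X,\W_p)\oplus\varphi(\F_{p-1},\V).
\]

Fix $S\subseteq\zo^m$. Except with probability $\eps_p$, the string $\X$ satisfies \eqref{eq:shift} for $E_p$ and $S$. Condition on a value of $\F_{p-1}$ for which it does. Let $S'$ be the set of seeds $w$ such that $E_p(\X,w)\oplus\varphi(\F_{p-1},y)\in S$ for some $y\in\zo^v$. This set is now fixed, and a union bound gives $\mu(S')\le2^v(\mu(S)+\eps_p)$. If $\Z\in S$ then $\W_p\in S'$, however $\V$ is correlated with $\W_p$. Therefore
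\[
\Pr[\Z\in S]\le\eps_p+2^{v+\Delta'}(\mu(S)+\eps_p)+o(1)\le2^{3d_p/A}\mu(S)+o(1),
\]
where we used $2^{3d_p/A}\eps_p=2^{-d_p/(4C)}=o(1)$. Since $3d_p/A\le d_1=O(\log n)$, Fact~\ref{fact:test} gives Property 2.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Take $C$ from Lemma~\ref{lem:shift}, and let $A=6C$. Put $\Z_{J+1}=\W$ and $\Z_j=E_j(\X_j,\Z_{j+1})$. Here $E_j$ comes from Lemma~\ref{lem:shift} with entropy $k_j$ and error $\eps_j=1/\log^{(j-1)}N$. Its output length is $\lceil\frac A2\log^{(j-1)}N\rceil$ for $j\ge2$, and $\lfloor(1-\alpha)k_1\rfloor$ for $j=1$. It needs a seed of length $(2C+o(1))\log^{(j)}N$, and $\Z_{j+1}$ is long enough.

Suppose that given $\F_j$, the string $\Z_{j+1}$ has gap $\Delta$ with error $o(1)$. Apply \eqref{eq:shift} with $z=0$. Given $\F_{j-1}$, every set $S$ satisfies
\[
\Pr[\Z_j\in S]\le\eps_j+2^\Delta(\mu(S)+\eps_j)+o(1).
\]
We have $2^\Delta\eps_j=o(1)$, because $\Delta=o(\log^{(j)}N)$. So given $\F_{j-1}$, the string $\Z_j$ has gap $\Delta$ with error $o(1)$. The output is $\Z_1$.
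\end{proof}

\section{Condensing and Extraction Lower Bounds}\label{sec:lower}

For a distribution $P$ on $\zo^m$ and a real number $D\ge1$, let
\[
\Heavy_D(P)=\{y:P(y)\ge1/D\}.
\]
This set has at most $D$ elements.

In Theorems~\ref{thm:lower} and~\ref{thm:rounds} we have $0<\eta\le1/4$. Put $\lambda=\Delta+\log(1/\eta)\ge2$ and $p=2^{-\lambda}$. Let $\bS\subseteq\zo^m$ contain each string independently with probability $p$.

The gap guarantee holds for every adversary, including one chosen after $\bS$. So Fact~\ref{fact:test} gives
\begin{equation}\label{eq:target}
\E_{\bS}\ \max_{\text{adversaries}}\ \Pr[\text{output}\in\bS]\le2^\Delta p+\eps=\eps+\eta.
\end{equation}

The following lemma is the step of both inductions. It is a version, for families of distributions, of the argument with disjoint sets in \cite{SV08}.

\begin{lemma}\label{lem:step}
Let $(P_x)$ be a finite family of distributions on $\zo^m$. Let $x$ be drawn from any distribution, and put $\bar P=\E_xP_x$. Let $D\ge1$ and $D'=2^{4\lambda D}$. Then
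\[
\E_{\bS}\max_xP_x(\bS)\ \ge\ \E_xP_x\big(\Heavy_D(P_x)\setminus\Heavy_{D'}(\bar P)\big)-2\eta.
\]
\end{lemma}
\begin{proof}
Write $A_x=\Heavy_D(P_x)\setminus\Heavy_{D'}(\bar P)$ and $w=\E_xP_x(A_x)$. We may assume $w>2\eta$. Call $x$ \emph{rich} if $P_x(A_x)\ge w-\eta$. Since $P_x(A_x)\le1$, a random $x$ is rich with probability at least $\eta$.

Every string $y$ satisfies $\Pr_x[y\in A_x]\le D/D'$. Indeed, this probability is zero if $y\in\Heavy_{D'}(\bar P)$, and otherwise
\[
\frac1{D'}>\bar P(y)\ge\frac{\Pr_x[y\in A_x]}D.
\]

Let $R=\lceil p^{-D}\ln(1/\eta)\rceil$, so that $R\le p^{-D}/\eta$. We greedily choose $R$ rich indices whose sets $A_x$ are pairwise disjoint. While fewer than $R$ have been chosen, the union of their sets has fewer than $RD$ elements. A random $A_x$ meets this union with probability less than
\[
\frac{RD^2}{D'}\le\frac{p^{-D}}\eta\cdot p^{-D}\cdot p^{4D}\le\frac{p^2}\eta\le\eta.
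\]
Here we used $D^2\le4^D\le p^{-D}$ and $p\le\eta$. So some rich index has a set that avoids the union, and the process continues.

The $R$ chosen sets are contained in $\bS$ independently, each with probability at least $p^D$. With probability at least $1-(1-p^D)^R\ge1-\eta$, one of them is contained in $\bS$. In that case $\max_xP_x(\bS)\ge w-\eta$. The expectation is therefore at least $(1-\eta)(w-\eta)\ge w-2\eta$.
\end{proof}

We also use a simple estimate. Suppose $c\ge2$, $a_0\ge0$ and $a_i=c\,2^{a_{i-1}}$. For $i\ge1$ we have $a_i\ge c$, so $2a_{i+1}\le2a_i2^{a_i}\le2^{2a_i}$. Hence
\begin{equation}\label{eq:tower}
2a_j\le\exp^{(j-1)}(2a_1)\qquad\text{for all }j\ge1.
\end{equation}

\subsection{oNOSF Sources}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let all blocks and the seed be uniform. For $0\le i\le K$, let $P_i$ be the distribution of the output conditioned on the first $\ell_i=\max\{0,\ell-ib\}$ blocks. Thus $P_i$ is a random distribution, determined by those blocks. Put
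\[
D_0=2^d,\qquad D_i=2^{4\lambda D_{i-1}},\qquad h_i=\E\big[P_i(\Heavy_{D_i}(P_i))\big].
\]
Only the seed is random in $P_0$, so $h_0=1$.

Fix $i\in[K]$, and consider the adversary who controls blocks $\ell_i+1,\dots,\ell_{i-1}$. After seeing the first $\ell_i$ blocks, it sets its own blocks so as to maximize $P_{i-1}(\bS)$. This is an online adversary with at most $b$ blocks.

For each value of the first $\ell_i$ blocks, apply Lemma~\ref{lem:step} to the family of possible distributions $P_{i-1}$, whose average is $P_i$. Averaging, and using \eqref{eq:target}, we get
\[
\eps+3\eta\ \ge\ \E\Big[P_{i-1}\big(\Heavy_{D_{i-1}}(P_{i-1})\setminus\Heavy_{D_i}(P_i)\big)\Big]\ \ge\ h_{i-1}-h_i.
\]
Hence $h_K\ge1-K(\eps+3\eta)=\eps+\eta$.

By averaging, we can fix the first $\min\{b,\ell_K\}$ blocks to constants so that the conditional expectation of $P_K(\Heavy_{D_K}(P_K))$ is still at least $\eps+\eta$. This defines an oNOSF source with at most $b$ bad blocks. The distribution $P_K$ now depends on only $u=\max\{0,\ell-(K+1)b\}$ further blocks.

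Let $S$ be the union of $\Heavy_{D_K}(P_K)$ over the values of these $u$ blocks. Then $|S|\le2^{un}D_K$, and the output lies in $S$ with probability at least $\eps+\eta$. By Fact~\ref{fact:test}, $\eta\le2^{\Delta+un-m}D_K$. Therefore
\[
m\le un+\log D_K+\lambda\le un+2\log D_K.
\]
Apply \eqref{eq:tower} with $a_i=\log D_i$ and $c=4\lambda$. Since $2a_1=2^{d+3}\lambda$, the theorem follows.
\end{proof}

\subsection{Protocols with Several Rounds}

Within a round, any of the players may be the last to speak. We combine the resulting constraints using the Loomis--Whitney inequality for product measures \cite{LW49,Fin92}. It states that if $G_1,\dots,G_k$ are events in a product of $k$ probability spaces, and $G_i$ does not depend on coordinate $i$, then
\[
\Pr\Big[\bigcap_iG_i\Big]^{k-1}\le\prod_i\Pr[G_i].
\]

\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
Split the players into $k\ge2$ groups of size at most $b$. Consider an execution in which everyone is honest, with output $\Z$. Fix a round. Let $\tau$ be the transcript of the earlier rounds, and let $x=(x_1,\dots,x_k)$ be the messages of the groups in this round. Write $P_\tau$, $P_{\tau,x}$ and $P_{\tau,x_{-i}}$ for the corresponding conditional distributions of $\Z$, where $x_{-i}$ omits $x_i$.

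Let $D\ge1$, $D'=2^{4\lambda D}$ and $D''=2^{5k\lambda D}$. We claim that
\begin{equation}\label{eq:round}
\Pr[\Z\in\Heavy_{D''}(P_\tau)]\ \ge\ \Pr[\Z\in\Heavy_D(P_{\tau,x})]-k(\eps+3\eta)-\eta.
\end{equation}

Group $i$ can behave honestly in the other rounds, and in this round choose $x_i$ to maximize $P_{\tau,x}(\bS)$ after seeing $x_{-i}$. By Lemma~\ref{lem:step} and \eqref{eq:target},
\[
\Pr\big[\Z\in\Heavy_D(P_{\tau,x})\setminus\Heavy_{D'}(P_{\tau,x_{-i}})\big]\le\eps+3\eta.
\]
So it suffices to show the following for each $\tau$: with probability at most $\eta$, the output lies in $\Heavy_{D'}(P_{\tau,x_{-i}})$ for all $i$ but not in $\Heavy_{D''}(P_\tau)$.

Fix $y\notin\Heavy_{D''}(P_\tau)$, and let $G_i$ be the event, over $x$, that $P_{\tau,x_{-i}}(y)\ge1/D'$. This event does not depend on $x_i$, and Markov's inequality gives $\Pr[G_i]\le D'P_\tau(y)$. By the Loomis--Whitney inequality,
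\[
\Pr\Big[\bigcap_iG_i\Big]\le\big(D'P_\tau(y)\big)^{k/(k-1)}\le P_\tau(y)\left(\frac{(D')^k}{D''}\right)^{1/(k-1)}\le\eta P_\tau(y).
\]
The last step uses $(D')^k/D''=2^{-k\lambda D}\le\eta^k$. Summing over $y$ proves \eqref{eq:round}.

Now let $D_0=1$ and $D_i=2^{5k\lambda D_{i-1}}$. The full transcript determines the output, so the output is then heavy with parameter $D_0$. Apply \eqref{eq:round} to rounds $r,r-1,\dots,1$ in turn. We find that the honest output lies in a fixed set of at most $D_r$ strings with probability at least
\[
1-rk(\eps+3\eta)-r\eta\ge\eps+\eta.
\]
Fact~\ref{fact:test} gives $m\le\log D_r+\lambda\le2\log D_r$. The lower bound follows from \eqref{eq:tower} with $c=5k\lambda$.

For the converse, the case $r=1$ is trivial, so let $r\ge2$. Take $A$ from Lemma~\ref{lem:chain} with $\alpha=1/4$. Each player sends $2m$ bits in round $1$, and $\lceil A\log^{(j-1)}m\rceil$ bits in round $j\ge2$. Let $\X_j$ be the concatenation of the messages of round $j$. Some player is good, so given the earlier rounds, the min-entropy of $\X_j$ is at least the length of one message.

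By Lemma~\ref{lem:brute}, given the first $r-2$ rounds, $\W=G(\X_{r-1},\X_r)$ has gap $O(\log^{(r-1)}m)$ with error $o(1)$. If $r=2$, let $\W$ have $m$ bits and output it. Otherwise, let $\W$ have $\lceil\frac A2\log^{(r-2)}m\rceil$ bits, apply Lemma~\ref{lem:chain} with $N=m$ and $J=r-2$, and truncate to $m$ bits.
\end{proof}

\section{Open Problems}

\begin{itemize}
\item Our constructions have error $o(1)$, but it decays slowly. Can one explicitly achieve gap $O(\log^{(K-1)}N+\log(1/\eps))$ for all $\eps$?
\item Theorem~\ref{thm:main} does not cover the points at which $(1-\rho)/\beta$ is an integer, or errors $\eps\ge1/(K+1)$. For a given $\beta$, what is the least error at which constant gap becomes possible?
\item Theorem~\ref{thm:rounds} needs error below $1/(rk+1)$. Does it hold for an error that is independent of the number of rounds?
\item What is the optimal trade-off between gap and output length when the good blocks have only a constant entropy rate?
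\end{itemize}

\begin{thebibliography}{AORSV20}
\small

\bibitem[AORSV20]{AORSV20} D. Aggarwal, M. Obremski, J. Ribeiro, L. Siniscalchi, and I. Visconti. How to extract useful randomness from unreliable sources. EUROCRYPT, 2020.

\bibitem[CG26]{CG26} E. Chattopadhyay and M. Gurumukhani. A resolution of Friedgut's conjecture on influential coalitions. arXiv:2609.16401, 2026.

\bibitem[CGR24]{CGR24} E. Chattopadhyay, M. Gurumukhani, and N. Ringach. On the existence of seedless condensers: exploring the terrain. FOCS, 2024.

\bibitem[CGRS24]{CGRS24} E. Chattopadhyay, M. Gurumukhani, N. Ringach, and R. A. Servedio. Condensing and extracting against online adversaries. arXiv:2411.04115, 2024.

\bibitem[CGRS25]{CGRS25} E. Chattopadhyay, M. Gurumukhani, N. Ringach, and R. A. Servedio. Improved bounds for coin flipping, leader election, and random selection. arXiv:2504.01856, 2025.

\bibitem[DMOZ23]{DMOZ23} D. Doron, D. Moshkovitz, J. Oh, and D. Zuckerman. Almost Chor--Goldreich sources and adversarial random walks. STOC, 2023.

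\bibitem[Fin92]{Fin92} H. Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Annals of Probability}, 1992.

\bibitem[Fri26]{Fri26} E. Friedgut. Small influential coalitions in $[0,1]^n$ via the junta theorem. arXiv:2610.03086, 2026.

\bibitem[GGL98]{GGL98} O. Goldreich, S. Goldwasser, and N. Linial. Fault-tolerant computation in the full information model. \emph{SIAM Journal on Computing}, 1998.

\bibitem[GLZ24]{GLZ24} J. Goodman, X. Li, and D. Zuckerman. Improved condensers for Chor--Goldreich sources. FOCS, 2024.

\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{Journal of the ACM}, 2009.

\bibitem[GVZ06]{GVZ06} R. Gradwohl, S. Vadhan, and D. Zuckerman. Random selection with an adversarial majority. CRYPTO, 2006.

\bibitem[LW49]{LW49} L. H. Loomis and H. Whitney. An inequality related to the isoperimetric inequality. \emph{Bulletin of the AMS}, 1949.

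\bibitem[NZ96]{NZ96} N. Nisan and D. Zuckerman. Randomness is linear in space. \emph{Journal of Computer and System Sciences}, 1996.

\bibitem[RSZ02]{RSZ02} A. Russell, M. Saks, and D. Zuckerman. Lower bounds for leader election and collective coin-flipping in the perfect information model. \emph{SIAM Journal on Computing}, 2002.

\bibitem[RZ01]{RZ01} A. Russell and D. Zuckerman. Perfect information leader election in $\log^*n+O(1)$ rounds. \emph{Journal of Computer and System Sciences}, 2001.

\bibitem[SV08]{SV08} S. Sanghvi and S. Vadhan. The round complexity of two-party random selection. \emph{SIAM Journal on Computing}, 2008.

\bibitem[TZS06]{TZS06} A. Ta-Shma, D. Zuckerman, and S. Safra. Extractors from Reed--Muller codes. \emph{Journal of Computer and System Sciences}, 2006.

\bibitem[Vad04]{Vad04} S. Vadhan. Constructing locally computable extractors and cryptosystems in the bounded-storage model. \emph{Journal of Cryptology}, 2004.

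\bibitem[WZ99]{WZ99} A. Wigderson and D. Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. \emph{Combinatorica}, 1999.

\bibitem[Zuc97]{Zuc97} D. Zuckerman. Randomness-optimal oblivious sampling. \emph{Random Structures and Algorithms}, 1997.

\end{thebibliography}

\end{document}
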